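\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}

\newcommand{\nQ}{\mathbb{Q}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
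\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{Schwede}{Schwede's Criterion}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Regularity of log canonical varieties is linear in the degree]{The Castelnuovo-Mumford Regularity of a log canonical variety is linear in its degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14Q20, 13D02; Secondary 14B05, 14F17}
\keywords{Castelnuovo-Mumford regularity, log canonical singularities, Du Bois singularities}

\begin{abstract}
We prove that a projective scheme of dimension $n$ and degree $d$ with Du Bois singularities has Castelnuovo-Mumford regularity at most $C(n)\,d$, for an explicit constant $C(n)=2^{O(n)}$. This covers all log canonical and semi-log canonical varieties. The scheme need not be a local complete intersection or Cohen-Macaulay, and nothing is assumed about its equations.
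\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, and let $X\subset\nP^r$ be a reduced closed subscheme with ideal sheaf $\sI_X$. Its {\em Castelnuovo-Mumford regularity} is
$$\reg X=\min\{\,l : H^i(\nP^r,\sI_X(l-i))=0\ \text{ for all } i>0\,\}.$$
The homogeneous ideal of $X$ is generated in degrees at most $\reg X$, and its $i$-th syzygies are generated in degrees at most $\reg X+i$. We write $n=\dim X$, and we let $d=\deg X$ be the sum of the degrees of the irreducible components of $X$.

A central problem, discussed at length in \cite{BM}, is to decide when $\reg X$ is bounded linearly in $d$. Eisenbud and Goto \cite{EG} conjectured that $\reg X\leq d-\codim X+1$ for every nondegenerate variety. This holds for curves \cite{GLP} and for nonsingular surfaces \cite{Laz}. For nonsingular $X$ of any dimension and degree $d\geq 2$, Mumford proved in \cite{BM} that
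\begin{equation}\label{mumford}
\reg X\leq (n+1)(d-2)+2.
\end{equation}
This was refined by Bertram, Ein and Lazarsfeld \cite{BEL} and by Kwak and Park \cite{KP}. Some hypothesis on the singularities is necessary. McCullough and Peeva \cite{MP} disproved the Eisenbud-Goto conjecture, and Choe \cite{Choe} constructed, in each fixed dimension $n\geq 3$, varieties whose regularity grows at least like $d^{\lfloor (n+1)/2\rfloor}$. So one wants to know for which singularities a linear bound survives.

Work on a parallel problem, in which $d$ is replaced by the degrees of a set of defining equations, points to log canonical singularities. The linear bound of \cite{BEL} for that problem was extended to local complete intersections with rational singularities by Chardin and Ulrich \cite{CU}, and to log canonical local complete intersections by de Fernex and Ein \cite{dFE}. Niu \cite{Niu} proved a linear bound for any homogeneous ideal, saturated or not, which defines a log canonical local complete intersection. These theorems do not by themselves give a bound in terms of $d$, because the cones of degree $d$ over $X$ need not generate $\sI_X$ at the singular points.

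For singular varieties, the linear bounds in $d$ in the literature mostly concern low dimension or isolated singularities. Niu \cite{Niu2} treated surfaces with rational, Gorenstein elliptic or log canonical singularities. Niu and Park \cite{NP} treated threefolds with rational or Cohen-Macaulay Du Bois singularities. Moraga, Park and Song \cite{MPS} bounded the regularity of $\sO_X$ for normal varieties with isolated $\nQ$-Gorenstein singularities. The first two papers use Lazarsfeld's projection method, which needs $X$ to be Cohen-Macaulay. From dimension three on, log canonical varieties need not be.

We prove a bound of Mumford's type in every dimension, for the whole class of Du Bois singularities.

\begin{theorem}\label{main}
Let $X\subset\nP^r$ be a reduced closed subscheme of dimension $n$ and degree $d$. If $X$ has Du Bois singularities, then
$$\reg X\leq 2^{6n+8}(n+1)^5\,d.$$
\end{theorem}

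The hypothesis is local on $X$, and no condition is imposed at the vertex of the affine cone. The scheme may be reducible, non-normal or of mixed dimension. Hypersurfaces show that the order of growth in $d$ is optimal.

\begin{corollary}\label{cor}
The bound of Theorem \ref{main} holds in each of the following cases.
\begin{enumerate}
\item $(X,\Delta)$ is log canonical or semi-log canonical for some effective $\nQ$-divisor $\Delta$.
\item $X$ is a union of log canonical centers of a log canonical pair.
\item $X$ has rational singularities.
\end{enumerate}
\end{corollary}

Indeed, all these schemes are Du Bois, by \cite{KK}, \cite[Chapter 6]{Kol} and \cite{Kov}.

As in \cite{Laz}, we choose a general projection $\pi:X\rightarrow\nP^N$ and study the kernel $\sE$ of a surjection from a sum of line bundles onto a twist of $\pi_*\sO_X$. In our situation $\sE$ is not locally free, and this is the main difficulty. We deal with it by examining the derived restriction of $\sE$ to {\em every} subvariety $W$ of $\nP^N$. On a resolution of $W$, this restriction turns out to be a direct summand of a complex built from jets of $X$ of order less than $2n+2$. The determinants of these jet sheaves are bounded linearly in $d$, uniformly in $W$. An induction on $\dim W$ then gives the vanishing of the cohomology of $\sE$. Each step of the induction adds a multiple of $d$ to the bound, whereas the usual induction by hyperplane sections multiplies the bounds.

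Sections 2, 3 and 4 are independent of each other. In section 2 we show that a Koszul complex on a Du Bois scheme splits off from a truncation of bounded order. This is the only place where the singularities are used. In section 3 we bound the determinants of the jet sheaves by intersection theory. In section 4 we prove a vanishing criterion for coherent sheaves on projective space, by reduction to positive characteristic. The last section combines the three results.

Two questions are left open. The first concerns the constant. For nonsingular varieties it is much worse than the one in (\ref{mumford}), so Theorem \ref{main} says nothing new about the Eisenbud-Goto conjecture in that case. We do not know how fast the best constant grows with $n$. The second concerns positive characteristic, where we expect the following analogue.

\begin{conjecture}
There is a constant $C(n)$ such that $\reg X\leq C(n)\deg X$ for every projective scheme $X$ of dimension $n$ with $F$-injective singularities over an algebraically closed field of positive characteristic.
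\end{conjecture}

\section{Koszul Complexes on Du Bois Schemes}

In this section we prove the splitting on which the argument rests. We first recall the description of Du Bois singularities that we use. It may be taken as the definition.

\begin{Schwede}[{\cite[Section 4]{Sch}}]
Let $Z$ be a reduced proper closed subscheme of a nonsingular variety $M$. For a log resolution $\mu:M'\rightarrow M$ of $Z$, set $G=\mu^{-1}(Z)_{\rm red}$.
\begin{enumerate}
\item If $\mu$ is an isomorphism outside $Z$, then $Z$ is Du Bois if and only if $\sO_Z\rightarrow R\mu_*\sO_G$ is an isomorphism.
\item If $Z$ is Du Bois, then for any nonzero ideal sheaf on $M$ there is a simultaneous log resolution $\mu$ of $Z$ and this ideal such that $\sO_Z\rightarrow R\mu_*\sO_G$ is an isomorphism.
\end{enumerate}
\end{Schwede}

By (1) and flat base change, the product of a Du Bois scheme with a nonsingular variety is Du Bois.

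A bar over an ideal denotes its integral closure. The last assertion of the next proposition is a case of the Brian\c{c}on-Skoda theorem for Du Bois singularities of Ma, McDonald, R.G. and Schwede \cite{MMRS}. We need a version for the whole Koszul complex. The idea of factoring a map through an exact Koszul complex on a blow-up is taken from their paper and from \cite[Section 9.6]{PAG}.

\begin{proposition}\label{split}
Let $Z\subsetneq M$ be a Du Bois closed subscheme of a nonsingular variety. Let $\sigma:\sN\rightarrow\sO_M$ be a nonzero map from a vector bundle of rank $N$, and set $\mf{a}=\sigma(\sN)\sO_Z$ and $m=N+1$. Let $K_Z$ be the Koszul complex of $\sigma|_Z$, and let $\ol{K}_Z$ be its quotient with terms
$$\ol{K}_Z^{\,-p}=\textstyle\bigwedge^p\sN\otimes\sO_Z/\ol{\mf{a}^{m-p}},\qquad 0\leq p\leq N.$$
Then $K_Z\rightarrow\ol{K}_Z$ has a left inverse in the derived category of $Z$. In particular $\ol{\mf{a}^m}\subseteq\mf{a}$.
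\end{proposition}

\begin{proof}
Choose $\mu$ as in (2) above for the ideal $\sigma(\sN)$, and write $\sigma(\sN)\sO_{M'}=\sO_{M'}(-A)$. Write $G=G'+G''$, where $G''$ is the sum of the components contained in $\Supp A$. For $j\geq1$, let $\sJ_j\subseteq\sO_G$ be the image of $\sO_{M'}(-jA)$.

At a point of $M'$, local equations $a,g',g''$ of $A,G',G''$ are monomials in a regular system of parameters. Moreover $g''$ divides $a$, and $g'$ is prime to $a$. So the annihilator of $a^j$ in $\sO_G$ is $(g')$, and we get a natural isomorphism
\begin{equation}\label{J}
\sO_{M'}(-jA)\otimes\sO_{G'}\cong\sJ_j .
\end{equation}

We claim that a local section $h$ of $\ol{\mf{a}^j}$ pulls back to a section of $\sJ_j$. Its pull-back vanishes on $G''$, since $G''$ is reduced and maps into the zero set of $\mf{a}$. Each component $\{g_i=0\}$ of $G'$ is normal, and on it the pull-back is integral over $(a^j)$, hence divisible by $a^j$. Therefore a lift of $\mu^*h$ to $M'$ lies in the monomial ideal
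$$(g'')\cap\bigcap_i(g_i,a^j)=(g'g'',a^j).$$
This proves the claim.

The sheaves $\mu^*\bigwedge^p\sN\otimes\sJ_{m-p}$ form a subcomplex $J$ of the Koszul complex $K_G$ of $\sigma$ on $G$. Since $m-p\geq 1$, (\ref{J}) identifies $J$ with the Koszul complex of the surjection $\mu^*\sN(A)|_{G'}\rightarrow\sO_{G'}$, twisted by $-mA$. Thus $J$ is exact.

Let $K'$ be the kernel of $K_Z\rightarrow\ol{K}_Z$. By the claim, the composition
$$K'\longrightarrow K_Z\longrightarrow R\mu_*K_G$$
factors through $R\mu_*J=0$. The second arrow is an isomorphism by the projection formula. Hence $K'\rightarrow K_Z$ is zero in the derived category, and so $K_Z\rightarrow\ol{K}_Z$ has a left inverse. The last assertion follows by taking cohomology in degree zero.
\end{proof}

\section{Determinants of Sheaves of Jets}

In this section $X\subset\nP^r$ is any reduced closed subscheme of dimension $n$ and degree $d$, and $\pi:X\rightarrow\nP^N$ is a linear projection whose center misses $X$. We estimate the sheaves which appear when Proposition \ref{split} is applied along a subvariety of $\nP^N$.

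For $\nQ$-divisors on a normal variety, we write $D\preceq D'$ if $D'-D$ is $\nQ$-linearly equivalent to an effective $\nQ$-divisor. A {\em resolution} of a projective variety $W$ is a birational morphism $\nu:Y\rightarrow W$ with $Y$ nonsingular and projective. The determinant of a coherent sheaf on $Y$ is regarded as a divisor class. It is additive in exact sequences, and it includes the contribution of the torsion.

We begin with an interpolation lemma.

\begin{lemma}\label{points}
Let $V$ be a normal projective scheme of pure dimension $e$ over a field containing $k$. Let $\Theta$ be an ample divisor on $V$ which is generated by a finite-dimensional $k$-vector space $\Sigma$ of sections. Let $D$ be a $\nQ$-Cartier $\nQ$-divisor and $b\geq0$ an integer such that $b\Theta-D$ is nef. Then there are $\binom{b+e}{e}$ reduced finite subschemes of $V\setminus\Supp D$, each cut out by $e$ general members of $\Sigma$, with the following property. A rational function $\varphi$ with $\dv\varphi+D\geq0$ which vanishes on all of them is zero.
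\end{lemma}

Here $\varphi$ is allowed to be zero on some components of $V$. The word ``general'' means that the members are chosen one after another, and each may be required to lie in a given dense open subset of $\Sigma$.

\begin{proof}
We use induction on $e$ and $b$. If $e=0$, take $V$ itself. Suppose $e>0$, and let $V_1$ be a general member of $\Sigma$. It is normal by Bertini's theorem. Choose $a>0$ such that $aD$ is Cartier. The condition on $\varphi$ says that $\varphi^a$ is a section of $\sO_V(aD)$, so it is inherited by $\varphi|_{V_1}$. By induction, vanishing on $\binom{b+e-1}{e-1}$ suitable subschemes of $V_1$ forces $\varphi|_{V_1}=0$. In that case $\dv\varphi+D-V_1\geq0$.

If $b=0$, then $(D-V_1)\cdot\Theta^{e-1}<0$ on every component of $V$, and so $\varphi=0$. If $b>0$, then $(b-1)\Theta-(D-V_1)$ is nef, and $\binom{b-1+e}{e}$ further subschemes force $\varphi=0$. The two binomial coefficients add up to $\binom{b+e}{e}$.
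\end{proof}

Let $W\subseteq\nP^N$ be a subvariety of positive dimension and $\nu:Y\rightarrow W$ a resolution. Let $\mf{a}\subseteq\sO_{Y\times X}$ be the ideal of $Y\times_{\nP^N}X$, a subscheme which is finite over $Y$. We denote by $H$ the class of $\nu^*\sO(1)$ and by $L$ the class of $\sO_X(1)$, and we use the same letters for their pull-backs. Then $\mf{a}(H+L)$ is globally generated. For $j\geq1$ we set
$$\sV_{j,b}=\pr_{1*}\big((\sO_{Y\times X}/\ol{\mf{a}^j})(bL)\big).$$
The point of the next proposition is that the bound does not depend on $W$.

\begin{proposition}\label{det}
The resolution $\nu$ can be chosen so that the following hold for all $1\leq j\leq b$.
\begin{enumerate}
\item $\sV_{j,b}$ has no associated point of codimension $\geq2$ in $Y$.
\item $\det\sV_{j,b}\preceq jb\binom{b+n}{n}(n+1)2^nd\cdot H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_i$ be the irreducible components of $X$, of dimensions $n_i$ and degrees $d_i$. The ideal of $W\times_{\nP^N}X_i$ in $W\times X_i$ is nonzero because $\dim W>0$. By flattening \cite{RG} and resolution of singularities, we can choose $\nu$ so that, for each $i$, the strict transform of the blow-up of this ideal is flat over $Y$. This strict transform is the blow-up of $Y\times X_i$ along $\mf{a}$, since both are the closure of the graph of the same rational map. Let $T_i$ be its normalization, and let $f:T=\coprod T_i\rightarrow Y$ be the projection. All fibers of $T_i\rightarrow Y$ have dimension $n_i$. Hence the image of a prime divisor of $T$ is either $Y$ or a prime divisor of $Y$.

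Write $\mf{a}\sO_T=\sO_T(-A)$ and $A=\sum a_EE$, and set
$$\xi=H+L-A,\qquad \Theta=L+\xi .$$
Both classes are base point free, and $\Theta$ is $f$-ample.

\smallskip
{\em Step 1. A filtration.} A local section $h$ of $\sO_{Y\times X}$ lies in $\ol{\mf{a}^j}$ if and only if $\ord_Eh\geq ja_E$ for all components $E$ of $A$. Here and below we only consider those $E$ which meet the inverse image of the open set on which $h$ is defined. List the pairs $(E,t)$ with $0\leq t<j$ and $ta_E\in\nZ$ as $(E_1,t_1),\ldots,(E_u,t_u)$, in such a way that $t_1\leq\cdots\leq t_u$. Define ideals
$$\mf{c}_\alpha=\{\,h : \ord_{E_\beta}h>t_\beta a_{E_\beta}\text{ for all }\beta<\alpha\,\}.$$
They decrease from $\mf{c}_1=\sO_{Y\times X}$ to $\mf{c}_{u+1}=\ol{\mf{a}^j}$. So $\sV_{j,b}$ has a filtration with quotients
$$\sG_\alpha=\pr_{1*}\big((\mf{c}_\alpha/\mf{c}_{\alpha+1})(bL)\big).$$

Fix $\alpha$, and write $(E,t)=(E_\alpha,t_\alpha)$, $a=a_E$ and $\sG=\sG_\alpha$. Suppose $E\subset T_i$. By the ordering of the pairs, a section $h$ of $\mf{c}_\alpha$ satisfies
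\begin{equation}\label{ord}
\ord_{E'}h\geq ta_{E'}\quad\text{for every component $E'$ of $A$.}
\end{equation}
It lies in $\mf{c}_{\alpha+1}$ exactly when this inequality is strict for $E'=E$. It follows that $\mf{c}_\alpha/\mf{c}_{\alpha+1}$ is a torsion-free sheaf on the image of $E$ in $Y\times X$, and hence $\sG$ is a torsion-free sheaf on $f(E)$. This proves (1).

\smallskip
{\em Step 2. The determinant of one quotient.} Set $c=\binom{b+n}{n}$. We show that
\begin{equation}\label{piece}
\det\sG\preceq bc\cdot f_*(\Theta^{n_i}\cdot E).
\end{equation}
The right side is effective, so we may assume $\sG\neq0$. Let $\widetilde{E}$ be the normalization of $E$. By (\ref{ord}), the $a$-th power of a local section $h$ of $\mf{c}_\alpha(bL)$ is a section of the line bundle $\sO_T(a(bL-tA))$. Its restriction to $E$ depends only on the class of $h$ modulo $\mf{c}_{\alpha+1}$, and it is zero only if that class is zero. Thus a section $\gamma$ of $\sG$ over an open set $U\subseteq Y$ gives a section $\gamma^{[a]}$ of this line bundle on the part of $\widetilde{E}$ over $U$.

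Let $\eta$ be the generic point of $f(E)$. Fix $0\neq\gamma_0\in\sG_\eta$, and set
$$D=\tfrac1a\dv\gamma_0^{[a]}\sim_{\nQ}(bL-tA)|_{\widetilde{E}} .$$
Restricting the quotient of two representatives to $E$ defines a $k(\eta)$-linear injection $\sG_\eta\rightarrow k(E)$, which we write as $\gamma\mapsto\gamma/\gamma_0$. Since $(\gamma/\gamma_0)^a\gamma_0^{[a]}=\gamma^{[a]}$, we have
\begin{equation}\label{poles}
\dv(\gamma/\gamma_0)+D\geq0\ \text{ over $U$, for all }\gamma\in\sG(U).
\end{equation}
Moreover $b\Theta-D\sim_{\nQ}(b-t)\xi+t(H+L)$ is semiample on $\widetilde{E}$, because $0\leq t\leq b$.

Apply Lemma \ref{points} to the fiber of $\widetilde{E}$ over $\eta$, whose dimension we call $e$. We obtain at most $c$ effective cycles $\Gamma_l$ on $\widetilde{E}$, each a proper intersection of $e$ members of $|\Theta|$, such that the evaluation map
\begin{equation}\label{eval}
\sG_\eta\longrightarrow\bigoplus_l\sO_{(\Gamma_l)_\eta},\qquad \gamma\mapsto\gamma/\gamma_0,
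\end{equation}
is injective. Let $\rho=\dim_{k(\eta)}\sG_\eta$. There are two cases.

If $f(E)$ is a divisor, then $e=n_i$ and $\det\sG=\rho f(E)$. By (\ref{eval}) we have $\rho f(E)\leq\sum_lf_*\Gamma_l$, and (\ref{piece}) follows.

If $f(E)=Y$, then $e=n_i-1$. Let $\psi:Y'\rightarrow Y$ be the normalization of $Y$ in a finite extension of $k(Y)$ over which all the schemes $(\Gamma_l)_\eta$ split. Each geometric point of $\coprod_l(\Gamma_l)_\eta$ gives a rational map $\tau:Y'\dashrightarrow\widetilde{E}$ over $Y$, which is defined in codimension one. The map (\ref{eval}) stays injective after the field extension. So we can choose $\tau_1,\ldots,\tau_\rho$ among these maps such that
$$\gamma_1\wedge\cdots\wedge\gamma_\rho\longmapsto\det\big(\tau_v^*(\gamma_w/\gamma_0)\big)_{1\leq v,w\leq \rho}$$
is nonzero. The sheaf $\sG$ is locally free in codimension one. By (\ref{poles}), this formula sends a local generator of $\det\sG$ to a rational function on $Y'$ whose divisor is at least $-\sum_v\tau_v^*D$. Therefore
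$$\psi^*\det\sG\ \preceq\ \sum_{v=1}^\rho\tau_v^*D\ \preceq\ b\sum_{v=1}^\rho\tau_v^*\Theta\ \preceq\ b\sum_{\text{all }\tau}\tau^*\Theta .$$
Push this forward to $Y$ and divide by $\deg\psi$. We get $\det\sG\preceq b\sum_lf_*(\Theta\cdot\Gamma_l')$, where $\Gamma_l'$ is the part of $\Gamma_l$ which dominates $Y$. Since $\Theta$ is base point free, the remaining components of $\Gamma_l$ contribute effective classes. This proves (\ref{piece}).

\smallskip
{\em Step 3. Summation.} Each $E$ occurs in exactly $ja_E$ of the pairs. So (\ref{piece}) gives
$$\det\sV_{j,b}\preceq jbc\sum_if_*(\Theta^{n_i}\cdot A|_{T_i}).$$
The class $\Xi=H+2L=\Theta+A$ is base point free. On $T_i$ we have
$$\Xi^{n_i+1}=\Theta^{n_i+1}+\sum_{l=0}^{n_i}\Xi^l\cdot\Theta^{n_i-l}\cdot A,$$
and every term on the right is represented by an effective cycle. Hence
$$f_*(\Theta^{n_i}\cdot A|_{T_i})\preceq f_*\big((H+2L)^{n_i+1}\cdot T_i\big)=(n_i+1)2^{n_i}d_i\cdot H,$$
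where the last equality is computed on $Y\times X_i$. Summing over $i$ proves (2).
\end{proof}

\section{A Vanishing Criterion on Projective Space}

In this section we show that a coherent sheaf has no higher cohomology once its derived restrictions to all subvarieties are controlled. We test positivity on Frobenius pull-backs after reduction to positive characteristic, a technique due to Arapura \cite{Ara}; see also \cite{Tot}. Its advantage here is that the subvarieties which occur may be arbitrarily complicated. They only contribute constants, and these disappear in the limit.

As before, for a resolution $\nu$ of a subvariety of $\nP^N$ we write $H$ for the class of $\nu^*\sO(1)$. Twists by $lH$ are denoted by $(l)$.

\begin{theorem}\label{vanishing}
Let $\sE$ be a coherent sheaf on $P=\nP^N$, and let $s\geq1$ be an integer. Assume that for every subvariety $W\subseteq P$ of positive dimension there are a resolution $\nu:Y\rightarrow W$ and a complex $C$ of coherent sheaves on $Y$, in degrees $-N,\ldots,0$, such that
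\begin{enumerate}
\item $L\nu^*\sE$ is a direct summand of $C$ in the derived category of $Y$;
\item $C^{-p}=\nu^*(\Omega_P^p(p))\otimes\sR_p$, where
$$\sO_Y(-D_p)^{\oplus\rho_p}\subseteq\sR_p\subseteq\sO_Y^{\oplus\rho_p}$$
for an effective divisor $D_p\preceq sH$.
\end{enumerate}
Then $H^i(P,\sE(l))=0$ for all $i>0$ and $l>(N+1)(Ns+1)$.
\end{theorem}

\begin{proof}
Set $w=(N+1)s$.

\smallskip
{\em Step 1. Reduction to finitely many subvarieties.} For each $W$, fix $\nu$ and $C$. Choose an integer $M\geq1$ and nonzero sections $g_p\in H^0(Y,\sO_Y(Ms))$ with $\dv g_p\geq MD_p$. Set $g=g_0\cdots g_N$, a section of $\sO_Y(Mw)$. Choose also a line bundle $\sA$ on $Y$ such that $R^i\nu_*\sA=0$ for $i>0$ and $\sG_W=\nu_*\sA$ is $0$-regular. The sheaf $\sG_W$ is torsion-free of rank one on $W$. Multiplication by $g$ gives an exact sequence
\begin{equation}\label{GW}
0\longrightarrow\sG_W(-Mw)\stackrel{g}{\longrightarrow}\sG_W\longrightarrow\sG_W'\longrightarrow0,
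\end{equation}
in which the support of $\sG'_W$ has dimension less than $\dim W$.

Every coherent sheaf on $P$ has a finite filtration whose quotients are twists of structure sheaves of subvarieties. Also, $\sO_W$ contains a twist of $\sG_W$, with quotient supported in smaller dimension. So if $u\geq1$, a sheaf with support of dimension at most $u$ has a finite filtration in which each quotient is either a twist of some $\sG_W$ with $\dim W=u$, or has support of dimension less than $u$.

Define finite sets $\mathcal{S}_N,\ldots,\mathcal{S}_0$ of sheaves as follows. Let $\mathcal{S}_N=\{\sO_P\}$. Given $\mathcal{S}_u$ with $u\geq1$, choose such a filtration of each of its members. Let $\mathcal{S}_{u-1}$ consist of the quotients with support of dimension less than $u$, together with the sheaves $\sG_W'$ for those $W$ which occur. The members of $\mathcal{S}_0$ have finite support.

\smallskip
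{\em Step 2. Reduction to positive characteristic.} We now have finitely many varieties, sheaves, sections and exact sequences. The splittings in (1) are given by finitely many maps and homotopies of bounded complexes of coherent sheaves. All these data are defined over a finitely generated $\nZ$-subalgebra of $k$. After localizing it, we may assume that the varieties $Y$ are smooth over it, that all the sheaves and all the kernels and cokernels involved are flat over it, and that $R\nu_*\sA$ commutes with base change. We may also assume that on the fibers each $\sG_W$ is $0$-regular and the members of $\mathcal{S}_0$ have finite support.

The splittings, the inclusions in (2), the inequalities $\dv g_p\geq MD_p$, the sequences (\ref{GW}) and the filtrations then persist on every closed fiber. By semicontinuity, it is enough to prove the vanishing on one such fiber. So we now work over a finite field and keep the same notation.

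\smallskip
{\em Step 3. The induction.} Let $q$ be a power of the characteristic, and let $\Phi$ denote the absolute $q$-power Frobenius. It is flat on $P$ and on each $Y$, and it commutes with $\nu$. We claim that for each $\sG\in\mathcal{S}_u$ there is a constant $c\geq0$, independent of $q$, such that
\begin{equation}\label{claim}
H^i(P,\sG\otimes^L(\Phi^*\sE)(l))=0\quad\text{for } i>0 \text{ and } l\geq q(N+1+uw)+c .
\end{equation}
If $u=0$, the complex in question has finite support and lives in degrees $\leq0$, so there is nothing to prove. Let $u\geq1$. Property (\ref{claim}) is preserved by extensions, and by twists if we change $c$. By induction, it therefore suffices to prove it for $\sG=\sG_W$ with $\dim W=u$, assuming that it holds for $\sG'_W$ with $u-1$ in place of $u$ and with a constant $c'$.

The bundle $\Omega_P^p(p)$ has a finite left resolution by sums of $\sO(-1),\ldots,\sO(-N-1)$. Also $H^i(Y,\sA(l))=0$ for $i>0$ and $l\geq0$. Hence
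$$H^i\big(Y,\sA(l)\otimes\Phi^*\nu^*(\Omega_P^p(p))\big)=0\quad\text{for } i>0 \text{ and } l\geq q(N+1).$$
Set $h=\lceil q/M\rceil$. By the flatness of $\Phi$ we have
$$\sO_Y(-qD_p)^{\oplus\rho_p}\subseteq\Phi^*\sR_p\subseteq\sO_Y^{\oplus\rho_p}.$$
Since $\dv g_p^h\geq qD_p$, multiplication by $g_p^h$ on $\Phi^*\sR_p$ factors through $\sO_Y^{\oplus\rho_p}$. So $g_p^h$ annihilates $H^i(Y,\sA(l)\otimes\Phi^*C^{-p})$ for $i>0$ and $l\geq q(N+1)$.

Fix $i>0$. The hypercohomology spectral sequence filters the graded module
$$\bigoplus_{l\geq q(N+1)}H^i(Y,\sA(l)\otimes\Phi^*C)$$
by subquotients of the modules $\bigoplus_{l\geq q(N+1)}H^{i+p}(Y,\sA(l)\otimes\Phi^*C^{-p})$, one for each $p=0,\ldots,N$. Thus it is annihilated by $g^h$. By (1) and the projection formula,
$$H^i(P,\sG_W\otimes^L(\Phi^*\sE)(l))=H^i(Y,\sA(l)\otimes\Phi^*L\nu^*\sE)$$
is a direct summand of its piece of degree $l$, compatibly with multiplication by $g$. So this group is also annihilated by $g^h$ when $l\geq q(N+1)$.

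Let $\mathscr{Q}$ be the cokernel of the injection $g^h:\sG_W(-hMw)\rightarrow\sG_W$. If $l-hMw\geq q(N+1)$, the long exact sequence now gives an injection
$$H^i(P,\sG_W\otimes^L(\Phi^*\sE)(l))\hookrightarrow H^i(P,\mathscr{Q}\otimes^L(\Phi^*\sE)(l)).$$
The sheaf $\mathscr{Q}$ has a filtration with quotients $\sG_W'(-jMw)$ for $0\leq j<h$. So the group on the right vanishes if $l-hMw\geq q(N+1+(u-1)w)+c'$. Since $hMw\leq qw+Mw$, we obtain (\ref{claim}) with $c=c'+Mw$.

Finally take $\sG=\sO_P$ and $u=N$. If $l>N+1+Nw=(N+1)(Ns+1)$, then (\ref{claim}) shows that $\Phi^*(\sE(l))=(\Phi^*\sE)(ql)$ has no higher cohomology for $q\gg0$. The map $\sO_P\rightarrow\Phi_*\sO_P$ splits, so $\sE(l)$ is a direct summand of $\Phi_*\Phi^*(\sE(l))$. Hence $\sE(l)$ has no higher cohomology.
\end{proof}

\section{The Bound for Castelnuovo-Mumford Regularity}

We now prove Theorem \ref{main}. Let $X\subset\nP^r$ be Du Bois of dimension $n$ and degree $d$, and set
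$$N=2n+1,\qquad m=N+1,\qquad P=\nP^N .$$
Enlarging the ambient space does not decrease $\reg X$, so we may assume $r>N$. The union of $X$ and the closure of its secant lines has dimension at most $N$. We choose a linear space $\Lambda$ of codimension $N+1$ which misses this set, and we let $\pi:X\rightarrow P$ be the projection from $\Lambda$. Write $S_m=H^0(\nP^r,\sO(m))$.

\begin{lemma}\label{surj}
The natural map $S_m\otimes\sO_P\rightarrow\pi_*\sO_X(m)$ is surjective.
\end{lemma}

\begin{proof}
The morphism $\pi$ is finite and injective. Let $x\in X$ be a closed point with maximal ideal $\mf{m}\subset\sO_{X,x}$. Let $\mf{a}\subset\sO_{X,x}$ be generated by the $N$ linear forms which define the span of $\Lambda$ and $x$. Then the fiber of $\pi_*\sO_X$ at $\pi(x)$ is $\sO_{X,x}/\mf{a}$.

Each line of the tangent cone of $X$ at $x$ is a limit of secant lines, so it misses $\Lambda$. Thus our linear forms have no common zero on the projectivized tangent cone, which means that $\mf{a}$ is a reduction of $\mf{m}$. Proposition \ref{split} gives $\mf{m}^m\subseteq\ol{\mf{a}^m}\subseteq\mf{a}$. Hence $S_m$ spans the fiber, and we conclude by Nakayama's lemma.
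\end{proof}

Set $\sB=S_m\otimes\sO_P(m-1)$ and $\sF=\pi_*\sO_X(2m-1)$. The lemma gives an exact sequence
\begin{equation}\label{E}
0\longrightarrow\sE\longrightarrow\sB\longrightarrow\sF\longrightarrow0 .
\end{equation}

\begin{proposition}\label{hyp}
The sheaf $\sE$ satisfies the hypotheses of Theorem \ref{vanishing} with $s=2^{6n+6}(n+1)^3d$.
\end{proposition}

\begin{proof}
Let $W\subseteq P$ be a subvariety of positive dimension, and choose $\nu:Y\rightarrow W$ as in Proposition \ref{det}. The graph of $\nu$ in $Y\times P$ is the zero scheme of the natural map
$$\sN=\nu^*(\Omega_P^1(1))\boxtimes\sO_P(-1)\longrightarrow\sO_{Y\times P}.$$
Let $\mf{b}$ be its ideal and $K$ the Koszul complex, which resolves $\sO_{Y\times P}/\mf{b}$. We pull (\ref{E}) back to $Y\times P$ without changing the notation. Then
$$R\pr_{1*}(K\otimes\sE)=L\nu^*\sE .$$

The scheme $Z=Y\times X$ is Du Bois. The pull-back of $\sN\rightarrow\sO$ to $Z$ extends to $Y\times\nP^r$, because $\Omega^1_P(1)$ is a subbundle of $H^0(P,\sO(1))\otimes\sO_P$ and linear forms on $P$ are linear forms on $\nP^r$. Its image in $\sO_Z$ is the ideal $\mf{a}$ of section 3. So Proposition \ref{split} applies. Twist the map $K_Z\rightarrow\ol{K}_Z$ by $(2m-1)L$ and push it forward by the finite morphism $1\times\pi$. We obtain a surjection of complexes
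$$\beta:K\otimes\sF\longrightarrow\ol{K}_{\sF}$$
which has a left inverse $\beta'$ in the derived category.

Let $\ol{K}_{\sB}$ be the quotient of $K\otimes\sB$ with terms $\bigwedge^p\sN\otimes\sB\otimes\sO/\mf{b}^{m-p}$. The quotient map $\alpha$ is a quasi-isomorphism. Indeed, if $A$ is the exceptional divisor of the blow-up of the nonsingular graph, then the derived direct image of $\sO(-jA)$ is $\mf{b}^j$ for $j\geq0$. So the complex with terms $\mf{b}^{m-p}\bigwedge^p\sN$ is the derived direct image of an exact Koszul complex, and it is therefore exact.

Since $\mf{b}^j\sO_Z\subseteq\ol{\mf{a}^j}$, we have a commutative diagram of complexes with exact rows, which defines $\widetilde{C}$:
$$
\begin{CD}
0@>>>K\otimes\sE@>>>K\otimes\sB@>\phi>>K\otimes\sF@>>>0\\
@. @V\gamma VV @V\alpha VV @V\beta VV\\
0@>>>\widetilde{C}@>>>\ol{K}_{\sB}@>\ol{\phi}>>\ol{K}_{\sF}@>>>0.
\end{CD}
$$
In the derived category we have $\beta'\ol{\phi}=\phi\alpha^{-1}$. So the pair $(\alpha^{-1},\beta')$ extends to a morphism of triangles $(\gamma',\alpha^{-1},\beta')$ from the lower row to the upper row. By the five lemma, $\gamma'\gamma$ is an isomorphism. Thus $K\otimes\sE$ is a direct summand of $\widetilde{C}$. The terms of $\widetilde{C}$ are supported on the graph, so $L\nu^*\sE$ is a direct summand of $C=\pr_{1*}\widetilde{C}$. This is hypothesis (1).

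To describe $C^{-p}$, set $j=m-p$ and $b=m+j-1$. At each point of $P$, the forms of degree $j-1$ map isomorphically onto the jets of order $j-1$. Hence $\pr_{1*}(\sO_P(j-1)\otimes\sO/\mf{b}^j)$ is a trivial bundle. It follows that
$$C^{-p}=\nu^*(\Omega^p_P(p))\otimes\sR_p,$$
where $\sR_p$ is the kernel of a surjection from a trivial bundle onto $\sV_{j,b}$.

The quotient $\sR_p^{**}/\sR_p$ is a subsheaf of $\sV_{j,b}$ supported in codimension at least two. It is zero by Proposition \ref{det}(1), so $\sR_p$ is reflexive. Let $\rho_p$ be its rank. Projecting the trivial bundle onto $\rho_p$ suitable summands gives an injection $\sR_p\rightarrow\sO_Y^{\oplus\rho_p}$. Its determinant vanishes on an effective divisor $D_p\sim\det\sV_{j,b}$. By Cramer's rule, $\sO_Y(-D_p)^{\oplus\rho_p}\subseteq\sR_p$ wherever $\sR_p$ is locally free. By reflexivity this inclusion holds everywhere.

Finally, $j\leq m$ and $j\leq b\leq2m-1$. So $jb\leq8(n+1)^2$ and $\binom{b+n}{n}\leq2^{5n+3}$, and Proposition \ref{det}(2) gives $D_p\preceq sH$. This is hypothesis (2).
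\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{hyp} and Theorem \ref{vanishing}, the sheaf $\sE(l)$ has no higher cohomology for $l>m(Ns+1)$. The same is true of $\sB(l)$. Set $l_0=m(Ns+1)+2m$. Then (\ref{E}) shows that, for $l\geq l_0$, we have $H^i(X,\sO_X(l))=0$ for $i>0$, and the map
$$S_m\otimes H^0(P,\sO(l-m))\longrightarrow H^0(X,\sO_X(l))$$
is surjective. This map factors through $H^0(\nP^r,\sO(l))$. Hence $H^i(\nP^r,\sI_X(l))=0$ for $i>0$ and $l\geq l_0$. For $i>n+1$ we have $H^i(\sI_X(l))=H^i(\sO_{\nP^r}(l))$ for every $l$. Therefore
$$\reg X\leq l_0+n+1=m^2s-ms+3m+n+1\leq m^2s=2^{6n+8}(n+1)^5d.\qedhere$$
\end{proof}

\begin{remark}
Suppose that $X$ is a union of irreducible components of the zero set of some forms of degree at most $\delta$. Then $\deg X\leq\delta^r$ by B\'ezout's inequality. So if $X$ is Du Bois, Theorem \ref{main} gives $\reg X\leq 2^{6n+8}(n+1)^5\delta^r$. In particular, a radical which defines a Du Bois scheme has singly exponential regularity, whatever the scheme structure given by the original equations.
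\end{remark}

\end{document}
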